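# The Farrell–Jones conjecture for Nil-groups, one-relator groups and graphs of groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Farrell–Jones assembly map for Bass's Nil-groups $NK_*$ is an isomorphism, with arbitrary additive coefficients, for every group with a finite-dimensional classifying space for proper actions. For such groups the $K$-theoretic Farrell–Jones conjecture is therefore equivalent to its analogue in homotopy $K$-theory. It follows that, among them, the conjecture passes to amalgamated products, HNN extensions and semidirect products with $\mathbb Z$. In particular it holds for all one-relator groups and all poly-free groups.

## 1. Introduction

Throughout, $K$ is nonconnective algebraic $K$-theory and $KH$ is homotopy $K$-theory. A *$\Gamma$-ring* is a ring with local units on which the group $\Gamma$ acts by automorphisms. Put
$$W_\Gamma(A)=\operatorname{cofib}\big(H^\Gamma(E_{\mathcal{VC}yc}\Gamma;\mathbf K_A)\to K(A\rtimes\Gamma)\big).$$
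We say that $\Gamma$ *satisfies FJ* if $W_\Gamma(A)=0$ for all $\Gamma$-rings $A$. This is the $K$-theoretic Farrell–Jones conjecture with coefficients in additive categories [BR]. To translate, replace an additive category by its ring of arrows, and a ring by its category of idempotent matrices.

Call $\Gamma$ *finite-dimensional* if its classifying space for proper actions $\underline E\Gamma$ has a finite-dimensional model. Call it *locally finite-dimensional* if all its finitely generated subgroups are finite-dimensional. Groups of finite cohomological dimension, hyperbolic groups, CAT(0) groups, mapping class groups and $GL_n(\mathbb Z)$ are finite-dimensional. So is the fundamental group of a finite graph of finite-dimensional groups. See [Lü1, Lü2, On].

### Previous results

Waldhausen [Wa] showed that Mayer–Vietoris sequences for amalgams and HNN extensions hold up to Nil-groups. He proved that these vanish when the edge rings are regular coherent. This gives the conjecture for torsion-free one-relator groups with *regular* coefficient rings.

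Bartels and Lück [BL1] proved that the $KH$-version of the conjecture passes from vertex stabilizers to a group acting on a tree. They asked whether the same holds in $K$-theory. Even the case $G\rtimes\mathbb Z$ has remained open. With arbitrary coefficients, the best results known to me cover:

- graphs of abelian groups [GMR] and acylindrical actions on trees [Kn];
- $G\rtimes\mathbb Z$ for $G$ virtually torsion-free hyperbolic [BFW];
- $G\rtimes\mathbb Z$ for $G$ one-ended hyperbolic, and for many relatively hyperbolic $G$ [AGH];
- *normally* poly-free groups, and $G\rtimes\mathbb Z$ for $G$ a right-angled Artin group [BKW].

Many one-relator groups, such as the hyperbolic ones, are covered by known theorems. The class as a whole is listed among the open cases in [Lü3].

### New results

**Theorem A.** *Let $\Gamma$ be locally finite-dimensional and let $A$ be a $\Gamma$-ring. Then $W_\Gamma(A)\to W_\Gamma(A[t])$ is an equivalence. Equivalently,*
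$$H_n^\Gamma(E_{\mathcal{VC}yc}\Gamma;\mathbf{NK}_A)\to NK_n(A\rtimes\Gamma)$$
*is bijective for all $n\in\mathbb Z$. Consequently the assembly maps for $(\Gamma,A)$ in $K$ and in $KH$ have equivalent cofibres.*

**Theorem B.**

1. *If $\Gamma$ acts on a tree without inversions, and the vertex stabilizers are locally finite-dimensional and satisfy FJ, then $\Gamma$ satisfies FJ.*
2. *If $\Gamma\to Q$ is a homomorphism, $Q$ satisfies FJ, and the preimages of the finite subgroups of $Q$ are locally finite-dimensional and satisfy FJ, then $\Gamma$ satisfies FJ.*

**Corollary C.** *The following groups satisfy FJ.*

1. *All one-relator groups.*
2. *All poly-free groups. More generally, all groups with a finite subnormal series whose factors have finite cohomological dimension and satisfy FJ.*
3. *Fundamental groups of arbitrary graphs of groups in which each vertex group embeds in a hyperbolic group, a CAT(0) group, a mapping class group or some $GL_n(\mathbb Z)$. This includes the mapping tori of all injective endomorphisms of such groups.*

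Theorem A also applies to groups for which FJ is unknown.

**Corollary D.** *If $\Gamma$ has finite cohomological dimension and $R$ is a regular noetherian ring, then $NK_*(R\Gamma)=0$ and $K(R\Gamma)\simeq KH(R\Gamma)$.*

Theorem B answers the question of Bartels and Lück, for the conjecture with coefficients, whenever the vertex groups are locally finite-dimensional. I do not remove that hypothesis. I make no claim about $L$-theory or about coefficients in higher categories.

### Method

We use the key idea of Cortiñas and Ellis [CE]. Their *Dirac extension* turns $W_\Gamma(A)$ into the $K$-theory of a single crossed product. As in their work, we then treat the homotopy invariant part by excision and the Nil part by trace methods.

Trace methods do not apply to $NK$ directly. However, $NK$ is a module over the Witt vectors [Wei], and these come from the $K$-theory of the nilpotent extensions $\mathbb Z[s]/s^m$; compare [Ef]. We construct an equivariant version of this action from a Calkin category of nonstandard permutation representations. If $\dim\underline E\Gamma=d$, this category fails to be connective by at most $d$. A dimension-shifting argument of Levy and Sosnilo [LS] then makes the Dundas–Goodwillie–McCarthy theorem available. The use of Calkin categories and saturation is inspired by Efimov [Ef].

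## 2. Results used

**(K1) Known cases and inheritance.** FJ holds for hyperbolic groups [BLR], CAT(0) groups [BL2, Weg], mapping class groups [BB] and $GL_n(\mathbb Z)$ [BLRR]. The following properties are standard [BR, BEL, Lü2].

- FJ passes to subgroups and to filtered colimits with arbitrary structure maps.
- If $G\to Q$ is a homomorphism, and FJ holds for $Q$ and for the preimages of its virtually cyclic subgroups, then it holds for $G$.
- If $G$ satisfies FJ, then assembly is an equivalence for every family containing $\mathcal{VC}yc$.
- $W_\Gamma(A)=\operatorname{colim}W_H(A)$, where $H$ runs over the finitely generated subgroups of $\Gamma$.

**(K2) The Dirac ring** [CE, §12]. For every $\Gamma$ there is a $\Gamma$-ring $\mathfrak F$, namely their $\mathfrak F^\infty$ for the family $\mathcal{VC}yc$, with the following properties. For every $\Gamma$-ring $A$ and every virtually cyclic $H\le\Gamma$, we have $K((\mathfrak F\otimes A)\rtimes H)=0$. Moreover, naturally in $A$,
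$$W_\Gamma(A)\simeq K((\mathfrak F\otimes A)\rtimes\Gamma).$$

**(K3) Mayer–Vietoris for $KH$** [BL1, §§10–11]. $KH$ has Mayer–Vietoris sequences for Waldhausen's generalized free products and Laurent extensions along pure inclusions with free complements. For unital $A$, the inclusions $A\rtimes H\subset A\rtimes G$ are of this kind. Excision extends the sequences to nonunital $A$. Hence, if $KH(A\rtimes-)$ vanishes on the vertex and edge groups of a finite graph of groups, it vanishes on the fundamental group.

**(K4) Nilpotent extensions.** Let $R_\bullet\to R_{-1}$ be an augmented simplicial connective ring spectrum over a fixed connective ring spectrum $R$. Assume that each $\pi_0R_p\to\pi_0R$ is onto with nilpotent kernel. If $|R_\bullet|\simeq R_{-1}$, then $|K(R_\bullet)|\simeq K(R_{-1})$.

Indeed, the relative $K$-theory of $R_p\to R$ equals the relative $TC$ [DGM], and $TC$ commutes with geometric realizations of connective ring spectra [CMM, §2].

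**(K5) The fundamental theorem** [Gr]. Let $\Lambda$ be a unital ring, $n\ge0$ and $z=t^{-1}$. The $n$-th $K$-group of the category of $z$-torsion perfect $\Lambda[z]$-complexes is $K_n(\operatorname{Nil}\Lambda)$. The localization boundary
$$\partial:K_{n+1}(\Lambda[t])\to K_{n+1}(\Lambda[z^{\pm1}])\to K_n(\operatorname{Nil}\Lambda)$$
maps $NK_{n+1}(\Lambda)$ isomorphically onto $\ker(K_n(\operatorname{Nil}\Lambda)\to K_n(\Lambda))$.

## 3. Dimension shifting

This section extends (K4) to certain nonconnective categories. The argument is adapted from [LS]; we prove the form we need.

We work with small idempotent complete stable $\infty$-categories and write $\hom$ for mapping spectra. Quotients of such categories are idempotent completed.

**Definition 3.1.** A *resolution over* $\mathcal C$ is an augmented simplicial object $(\mathcal C_p)_{p\ge-1}$ in categories under and over $\mathcal C$,
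$$\mathcal C\xrightarrow{\,j\,}\mathcal C_p\to\mathcal C,$$
with composite the identity and with $j(\mathcal C)$ generating $\mathcal C_p$. The augmented monads $M_p=j^*j_!$ on $\operatorname{Ind}\mathcal C$ are required to satisfy:

- **(R)** $|M_\bullet|\simeq M_{-1}$.
- **(N)** With $I_p=\operatorname{fib}(M_p\to\mathrm{id})$, the multiplication $I_p^m\to M_p$ is nullhomotopic for some $m$.

The resolution is *$K$-exact* if $|K(\mathcal C_\bullet)|\simeq K(\mathcal C_{-1})$. It is *connective*, with respect to a set $\mathcal A$ of generators of $\mathcal C$, if $\hom(a,M_pb)$ is connective for all $a,b\in\mathcal A$ and all $p$. In that case the retract $\hom(a,b)$ is connective too.

A connective resolution is $K$-exact. To see this, apply (K4) to the endomorphism rings of finite sums of objects of $\mathcal A$, and pass to the filtered colimit.

Now let $\mathcal J$ be a set of objects of $\operatorname{Ind}\mathcal C$, and put
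$$\mathcal T=\mathcal J^\perp=\{Z:\hom(J,Z)=0\text{ for all }J\in\mathcal J\}.$$
Call $\mathcal T$ *admissible* if it is closed under colimits and under all the $M_p$. Let $L:\operatorname{Ind}\mathcal C\to\mathcal T$ be left adjoint to the inclusion.

Assume that $\mathcal T$ is admissible. The quotient $\mathcal T_p=\operatorname{Ind}\mathcal C_p/\langle j_!\mathcal J\rangle$ is functorial in $p$. It is identified with the full subcategory $\{Z:j^*Z\in\mathcal T\}$. This subcategory is closed under colimits, so it is compactly generated by the image of $\mathcal C$. Since $j_!\mathcal T\subset\mathcal T_p$, the monad of $\mathcal T\to\mathcal T_p$ is $M_p|_{\mathcal T}$. Thus the categories of compact objects $\mathcal Q_p=\mathcal T_p^\omega$ form a resolution over $\mathcal Q=\mathcal T^\omega$.

**Proposition 3.2.** *Let $\mathcal C_\bullet$ be connective with respect to $\mathcal A$, and let $\mathcal T$ be admissible. Suppose that, for some $d\ge0$, the spectrum $\hom(a,Lb)$ is $(-d)$-connective for all $a,b\in\mathcal A$. Then $\mathcal Q_\bullet$ is $K$-exact.*

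*Proof.* Call $Z\in\operatorname{Ind}\mathcal C$ *$k$-connective* if all the spectra $\hom(a,Z)$, $a\in\mathcal A$, are $k$-connective. A connective object is a filtered colimit of objects built from $\mathcal A$ by finite colimits. This has two consequences.

(a) Each $M_p$ preserves connective objects.

(b) Each connective object of $\mathcal T$ is a filtered colimit of $(-d)$-connective objects of $\mathcal Q$. This follows by applying $L$.

We use induction on $d$. If $d=0$, then by (a) the resolution $\mathcal Q_\bullet$ is connective with respect to the objects $La$, and we are done. Let $d>0$.

*Step 1: projective objects.* Say that $Z\in\mathcal T$ has *dimension $\le e$* if $\hom(Z,Z')$ is $(-e)$-connective for all connective $Z'\in\mathcal T$. Say that $Z$ is *projective* if it is connective and has dimension $\le0$. Each $La$ has dimension $\le0$.

Let $Z\in\mathcal T$ be connective. Put $Z^{(0)}=Z$, and obtain $Z^{(i+1)}$ by coning off all maps $La[k]\to Z^{(i)}$ with $a\in\mathcal A$ and $k\le0$. By compactness, $Z^{(\infty)}=\operatorname{colim}Z^{(i)}$ is $1$-connective. Hence $U=\operatorname{fib}(Z\to Z^{(\infty)})$ is connective.

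The object $U$ is a sequential colimit whose successive cofibres are sums of objects $La[k]$ with $k\le0$. For connective $Z'\in\mathcal T$, the spectrum $\hom(U,Z')$ is therefore the limit of a tower of connective spectra with connective fibres. Such a limit is connective, so $U$ is projective.

We have obtained a fibre sequence $Z_1\to U\to Z$ with $U$ projective and $Z_1$ connective. If $Z$ has dimension $\le e$ with $e\ge1$, then $Z_1$ has dimension $\le e-1$. Now $La[d]$ is connective of dimension $\le d$, so after $d$ such steps we reach a projective object. Thus there is a set $\mathcal U$ of projective objects whose thick closure $\mathcal C'\subset\mathcal T$ contains $\mathcal Q$.

*Step 2: a new connective resolution.* Let $\mathcal C'_p\subset\mathcal T_p$ be the thick closure of $j_!\mathcal U$. It contains $\mathcal Q_p$. The associated monad $M'_p$ on $\operatorname{Ind}\mathcal C'$ is given by the bimodule
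$$(U,U')\mapsto\hom_{\mathcal T}(U,M_pU').$$
By (a), this is connective for $U,U'\in\mathcal U$.

Condition (N) holds because the $m$-fold multiplication factors through $\hom(U,I_p^mU')\to\hom(U,M_pU')$.

For (R), note that the $r$-skeleton of a simplicial connective object maps to the realization with $(r+1)$-connective cofibre. So $\hom(U,-)$ commutes with such realizations when $U$ is projective.

Hence $\mathcal C'_\bullet$ is a connective resolution, and is $K$-exact.

*Step 3: the quotient.* Let $r:\operatorname{Ind}\mathcal C'\to\operatorname{Ind}\mathcal Q=\mathcal T$ be restriction. It preserves colimits and extends the inclusion $\mathcal C'\subset\mathcal T$. We have $rM'_p\simeq M_pr$, since both functors preserve colimits and they agree on $\mathcal C'$. So $\mathcal T'=\mathcal Q^\perp=\ker r$ is admissible. Its associated resolution is $\mathcal C'_\bullet/\mathcal Q_\bullet$.

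Let $L'$ be the localization onto $\mathcal T'$, and let $U,U'\in\mathcal U$. Write $U'=\operatorname{colim}q_i$ in $\mathcal T$ as in (b). Then
$$\hom(U,L'U')=\operatorname{cofib}\big(\operatorname{colim}_i\hom_{\mathcal T}(U,q_i)\to\hom_{\mathcal T}(U,U')\big).$$
The source is $(-d)$-connective and the target is connective, so the cofibre is $(1-d)$-connective. By induction, $\mathcal C'_\bullet/\mathcal Q_\bullet$ is $K$-exact. The localization sequences now show that $\mathcal Q_\bullet$ is $K$-exact. ∎

## 4. Nonstandard permutation representations

In this section and the next, $\Gamma$ is countable and $\underline E\Gamma$ has a $d$-dimensional model. We may take the model to be countable: start with a countable invariant subcomplex, and enlarge it countably many times to make the fixed sets of all finite subgroups contractible.

Call a $\Gamma$-set *proper* if its stabilizers are finite. The cellular chain complex $P$ of our model has two properties:

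- It lies in degrees $0,\dots,d$, and each $P_i$ is the permutation module of a countable proper $\Gamma$-set.
- The augmentation $P\to\mathbb Z$ is a chain homotopy equivalence over every finite subgroup.

### Galaxies and matrices

Fix a nonprincipal ultrafilter on $\mathbb N$, and write ${}^*S$ for the ultrapower of a set $S$. A subset or function is *internal* if it is an ultraproduct of subsets or functions. An ultraproduct of finite sets is *hyperfinite*. We use three instances of countable saturation [Go].

- **(S1)** A cover of a hyperfinite set by countably many internal sets has a finite subcover.
- **(S2)** If a countable union $C$ of hyperfinite sets lies in a countable intersection of internal sets, then some hyperfinite set lies between the two.
- **(S3)** A function from such a $C$ to an ultrapower that is internal on each hyperfinite subset extends to an internal function on a hyperfinite set containing $C$.

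A *galaxy* is a countable union of hyperfinite subsets of ${}^*S$, for some countable set $S$. It is a *$\Gamma$-galaxy* if $S$ is a $\Gamma$-set and the union is $\Gamma$-invariant.

Let $C,C'$ be galaxies and $V$ an abelian group. Define $\operatorname{Mat}(C,C';V)$ to be the group of functions $\varphi:C'\times C\to{}^*V$ with the following property. For each hyperfinite $F\subset C$ there is a hyperfinite $F'\subset C'$ such that $\varphi|_{C'\times F}$ is supported on $F'\times F$ and is internal there.

Hyperfinite sums define an associative matrix product, in which coefficients multiply by tensor product. The matrices for which $F'$ can be chosen independently of $F$ form an ideal $\operatorname{Mat}^f$. For $\Gamma$-galaxies and a $\Gamma$-module $V$, the group $\Gamma$ acts by
$$(\gamma\varphi)(c',c)=\gamma\big(\varphi(\gamma^{-1}c',\gamma^{-1}c)\big).$$

A countable disjoint union of galaxies is a galaxy. By (S1), $\operatorname{Mat}(-,C';V)$ turns such unions into products. For a countable set $S$, write $\mathbb Z[S]\otimes C$ for the galaxy $S\times C$. This is functorial in matrices on $C$ and in homomorphisms $\mathbb Z[S]\to\mathbb Z[S']$. Equivariantly,
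$$\operatorname{Mat}(\mathbb Z[S]\otimes C,C';V)=\operatorname{Hom}(\mathbb Z[S],\operatorname{Mat}(C,C';V)).\tag{4.1}$$

For $\Gamma$-galaxies in the same ultrapower, write $C\Subset D$ if $C\subset F\subset D$ for some hyperfinite $F$.

**Lemma 4.1.** *Let $C$ be a $\Gamma$-galaxy.*

1. *For any countable, possibly empty, family of $D_i\Supset C$, there is a $D$ with $C\Subset D\Subset D_i$ for all $i$.*
2. *Restriction induces an isomorphism*
$$\operatorname*{colim}_{D\Supset C}\operatorname{Mat}(D,C';V)\cong\operatorname{Mat}^f(C,C';V).$$
*For a $\Gamma$-galaxy $C'$ and a $\Gamma$-module $V$, this colimit commutes with $\operatorname{Hom}_\Gamma(P,-)$.*

*Proof.* Suppose given countably many hyperfinite sets $F_i\supset C$. By (S2) there is a hyperfinite $F$ with $C\subset F\subset\bigcap_{i,\gamma}\gamma F_i$. Then $D=\Gamma F$ satisfies $C\Subset D\subset F_i$. This proves (1). It also shows that every hyperfinite set containing $C$ contains some $D\Supset C$.

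Restriction from $D\Supset C$ lands in $\operatorname{Mat}^f$. Surjectivity in (2) follows from (S3) and the preceding observation.

For injectivity, let $C\subset F\subset D$ with $F$ hyperfinite, and suppose that a matrix on $D$ vanishes on $C$. Its zero columns in $F$ form a hyperfinite set containing $C$. So it vanishes on some $D'\Supset C$.

Finally, the colimit is countably directed by (1), so it commutes with countable limits. ∎

### A resolution

Let $\Delta=\coprod_{H\text{ finite}}\Gamma/H$. Consider the augmented simplicial $\Gamma$-module
$$V_p=\mathbb Z[\Delta^{p+1}],\qquad V_{-1}=\mathbb Z.$$
Let $TV_p$ be the unital tensor algebra. Fix $m\ge2$, and put $R_p=TV_p/(V_p)^m$. Thus $R_{-1}=\mathbb Z[s]/s^m$.

Define additive categories $\mathcal E$ and $\mathcal E_p$ whose objects are the $\Gamma$-galaxies and whose morphisms are
$$\mathcal E(C,C')=\operatorname{Mat}(C,C';\mathbb Z)^\Gamma,\qquad\mathcal E_p(C,C')=\operatorname{Mat}(C,C';R_p)^\Gamma.$$
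Let $\mathcal A\subset\mathcal E$ and $\mathcal A_p\subset\mathcal E_p$ be the full subcategories on finite sums of objects $\mathbb Z[S]\otimes C$, with $S$ countable and proper. These categories are essentially small.

For every $\Gamma$-galaxy $C$, the complex $P\otimes C$ is a bounded complex in $\mathcal A$. For $a\in\mathcal A$, the map $P\otimes a\to a$ is a homotopy equivalence. This is because $P\otimes\mathbb Z[S]\to\mathbb Z[S]$ is a $\Gamma$-homotopy equivalence when $S$ is proper.

Write $\operatorname{Perf}$ of an additive category for the idempotent completion of its $\infty$-category of bounded complexes. Put
$$\mathcal C=\operatorname{Perf}(\mathcal A)^{op},\qquad\mathcal C_p=\operatorname{Perf}(\mathcal A_p)^{op}.$$
Then $\operatorname{Ind}\mathcal C$ is the derived category of covariant additive functors $\mathcal A\to\mathrm{Ab}$.

**Lemma 4.2.** *$\mathcal C_\bullet$ is a connective resolution over $\mathcal C$.*

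*Proof.* Connectivity is clear, and (N) holds because the $m$-th power of the augmentation ideal of $R_p$ is zero. For (R), formula (4.1) gives
$$\mathcal A_\bullet(\mathbb Z[S]\otimes C,b)=\bigoplus_{k<m}\ \prod_{[x]\in\Gamma\backslash S}\operatorname{Mat}(C,b;V_\bullet^{\otimes k})^{\Gamma_x}.$$
The finite group $\Gamma_x$ fixes a point of $\Delta^k$. So $V_\bullet^{\otimes k}=\mathbb Z[(\Delta^k)^{\bullet+1}]\to\mathbb Z$ has a $\Gamma_x$-equivariant extra degeneracy. Each factor therefore has an extra degeneracy, and so does the product. ∎

### Its Calkin quotient

For a $\Gamma$-galaxy $C$, define objects of $\operatorname{Ind}\mathcal C$ by
$$h^C=\mathcal A(P\otimes C,-),\qquad J^C=\operatorname*{colim}_{D\Supset C}h^D.$$
There is a natural map $J^C\to h^C$. For $a\in\mathcal A$, the object $h^a$ is equivalent to the generator $\mathcal A(a,-)$.

Let $\mathcal T$ be the right orthogonal of all the $J^C$.

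**Proposition 4.3.** *$\mathcal T$ is admissible, and the associated resolution $\mathcal Q_\bullet$ is $K$-exact.*

*Proof.* For $Z\in\operatorname{Ind}\mathcal C$, put $Z\langle C\rangle=\hom(h^C,Z)$. This is the total complex of $Z(P\otimes C)$. We claim that
$$Z\in\mathcal T\iff Z\langle C\rangle\to Z\langle D\rangle\text{ is zero on homology whenever }C\Subset D.\tag{4.2}$$

The map in question factors through $\hom(J^C,Z)$, which gives "$\Rightarrow$".

Conversely, assume the condition on the right. By Lemma 4.1(1), each such map is a composite of two maps that are zero on homology. Since $\mathbb Z$ has global dimension one, it is nullhomotopic. So the pro-object $(Z\langle D\rangle)_{D\Supset C}$ is zero, and its limit $\hom(J^C,Z)$ vanishes. This proves (4.2).

By (4.2), the stable subcategory $\mathcal T$ is closed under sums, and hence under colimits.

For $a\in\mathcal A$, put $Z^a=\operatorname{cofib}(J^a\to h^a)$. By (4.1) and Lemma 4.1(2), $M_pZ^a$ is the functor
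$$\Phi(b)=\operatorname{cone}\Big(\operatorname{Hom}_\Gamma\big(P,\operatorname{Mat}^f(a,b;R_p)\big)\to\operatorname{Hom}_\Gamma\big(P,\operatorname{Mat}(a,b;R_p)\big)\Big).\tag{4.3}$$
The same formula with $\mathbb Z$ in place of $R_p$ describes $Z^a$. We show that both functors lie in $\mathcal T$.

Formula (4.3) makes sense for all $b\in\mathcal E$, and $\Phi(P\otimes C)\to\Phi(C)$ is a quasi-isomorphism. Indeed, apply $\operatorname{Mat}(a,-\otimes C;R_p)$, or its subfunctor $\operatorname{Mat}^f$, to the augmented complex $P\to\mathbb Z$. The result is contractible over every finite subgroup, so it becomes acyclic under each $\operatorname{Hom}_\Gamma(P_i,-)$.

If $C\Subset D$, the inclusion maps $\operatorname{Mat}(a,C;R_p)$ into $\operatorname{Mat}^f(a,D;R_p)$. This provides a nullhomotopy of the map of cones $\Phi(C)\to\Phi(D)$. By (4.2), $M_pZ^a$ lies in $\mathcal T$. The same argument applies to $Z^a$.

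It follows that $Z^a=Lh^a$. These objects generate $\mathcal T$ under colimits and shifts, so $M_p\mathcal T\subset\mathcal T$. Thus $\mathcal T$ is admissible. Finally, (4.3) shows that $Z^a(b)$ is $(-d)$-connective. Proposition 3.2 now applies. ∎

Put $\mathcal R_p=\mathcal Q_p^{op}$. We have functors $\operatorname{Perf}(\mathcal A_p)\to\mathcal R_p$, natural in $p$. Since $K$-theory is naturally invariant under passage to opposite categories,
$$|K(\mathcal R_\bullet)|\simeq K(\mathcal R_{-1}).\tag{4.4}$$

## 5. The action on Nil-groups

Let $A$ be a unital $\Gamma$-ring. Put
$$\Lambda=A\rtimes\Gamma,\qquad\Lambda_p=(A\otimes TV_p)\rtimes\Gamma.$$
Thus $\Lambda_{-1}=\Lambda[t]$. These tensor algebras are not truncated.

**Proposition 5.1.** *The map $\pi_{n+1}|K(\Lambda_\bullet)|\to K_{n+1}(\Lambda[t])$ is surjective for all $n\ge0$.*

*Proof.* The summand $K_{n+1}(\Lambda)$ is clearly in the image. We treat $NK_{n+1}(\Lambda)$.

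*Step 1: Nil classes are products.* Let $\operatorname{Nil}^m\Lambda$ be the exact category of pairs $(Y,\nu)$, where $Y$ is a finitely generated projective $\Lambda$-module and $\nu^m=0$. Letting $s$ act on $Y[t]$ by $\nu t$ gives a biexact functor
$$\operatorname{Nil}^m\Lambda\times\operatorname{Proj}(\mathbb Z[s]/s^m)\to\operatorname{Proj}\Lambda[t].$$
For $y\in K_n(\operatorname{Nil}^m\Lambda)$, put $\theta(y)=y\cdot[1-s]$. This class vanishes at $t=0$, so it lies in $NK_{n+1}(\Lambda)$.

We claim that every element of $NK_{n+1}(\Lambda)$ equals $\theta(y)$ for some $m$ and $y$. Let $B=\mathbb Z[\sigma]/\sigma^m$, with $\sigma$ acting by $\nu$. The pairing
$$\operatorname{Nil}^m\Lambda\times\operatorname{Proj}B[z]\to\operatorname{Proj}\Lambda[z]$$
is compatible with inverting $z$, and hence with localization boundaries. Therefore
$$\partial\theta(y)=\pm\,y\cdot\partial[1-\sigma z^{-1}]=\pm\,y\cdot\big([\operatorname{cone}(z-\sigma)]-[\operatorname{cone}(z)]\big)=\pm(y-y_0).$$
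Here $y_0$ is the image of $y$ under $(Y,\nu)\mapsto(Y,0)$. It vanishes if $y$ maps to zero in $K_n(\Lambda)$. Since $\operatorname{Nil}\Lambda=\bigcup_m\operatorname{Nil}^m\Lambda$, the claim follows from (K5).

Fix $m$ and $y$, and use this $m$ in Section 4.

*Step 2: the target of the action.* For a unital ring $\Omega$, let $\mathcal O(\Omega)$ be the additive category of galaxies, without group action, with morphisms $\operatorname{Mat}(C,C';\Omega)$. Let $\mathcal H(\Omega)$ be the full subcategory of hyperfinite sets. Put
$$\operatorname{Cal}(\Omega)=\operatorname{Perf}\mathcal O(\Omega)/\operatorname{Perf}\mathcal H(\Omega).$$
The category $\mathcal O(\Omega)$ has countable sums, so its $K$-theory vanishes. The category $\mathcal H(\Omega)$ is equivalent to the ultrapower of the category of finitely generated free $\Omega$-modules.

For a spectrum $E$, put ${}^*E=\operatorname{colim}_I\prod_IE$, where $I$ runs over the ultrafilter. This functor is exact, and $\pi_k({}^*E)={}^*(\pi_kE)$. Since $K$ commutes with filtered colimits, the coordinate projections give a natural map
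$$K(\operatorname{Cal}\Omega)\simeq\Sigma K(\mathcal H(\Omega))\to\Sigma\,{}^*K(\Omega).\tag{5.1}$$
The composite $K(\Omega)\to K(\mathcal H(\Omega))\to{}^*K(\Omega)$ is the diagonal.

*Step 3: the action.* Let $C$ be a $\Gamma$-galaxy. Define a ring homomorphism
$$\rho_C:\Lambda\to\operatorname{End}_{\mathcal O(\Lambda_p)}(C)$$
by letting $\rho_C(a\gamma)$ have entry $a\gamma$ at each position $(\gamma c,c)$, and zero elsewhere. Then $Y\otimes_\Lambda C$ is defined in the idempotent completion of $\mathcal O(\Lambda_p)$, for every finitely generated projective right $\Lambda$-module $Y$.

Regard an invariant matrix $\varphi_k\in\operatorname{Mat}(C,C';V_p^{\otimes k})^\Gamma$ as a matrix over $\Lambda_p$. It commutes with $\rho(a)$ for $a\in A$. It also commutes with $\rho(\gamma)$, because by invariance
$$(\rho(\gamma)\varphi_k)(c',c)=\gamma\cdot\varphi_k(\gamma^{-1}c',c)=\varphi_k(c',\gamma c)\cdot\gamma=(\varphi_k\rho(\gamma))(c',c).$$
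We can therefore define a pairing on $\operatorname{Nil}^m\Lambda\times\mathcal E_p$ by
$$((Y,\nu),C)\mapsto Y\otimes_\Lambda C,\qquad\sum_{k<m}\varphi_k\mapsto\sum_{k<m}\nu^k\otimes\varphi_k.$$
It respects composition because $\nu^m=0$. It is natural in $p$, and it sends exact sequences in the first variable to split exact sequences. With $\mathcal N=D^b(\operatorname{Nil}^m\Lambda)$, we obtain exact functors
$$\mathcal N\otimes\operatorname{Perf}(\mathcal A_p)\to\operatorname{Perf}\mathcal O(\Lambda_p).\tag{5.2}$$
Nonequivariantly, $P\to\mathbb Z$ is a homotopy equivalence. So the augmentation gives a natural equivalence in $\operatorname{Perf}\mathcal O(\Lambda_p)$,
$$Y\otimes_\Lambda(P\otimes C)\simeq Y\otimes_\Lambda C.\tag{5.3}$$

We claim that (5.2) descends, naturally in $p$, to
$$\mathcal N\otimes\mathcal R_p\to\operatorname{Cal}(\Lambda_p).\tag{5.4}$$
Pass to opposite categories and Ind-completions. The category $\operatorname{Ind}(\mathcal N^{op}\otimes\mathcal Q_p)$ is the quotient of $\operatorname{Ind}(\mathcal N^{op}\otimes\mathcal C_p)$ by the localizing subcategory generated by the objects $(Y,\nu)\otimes j_!J^C$. By (5.3), such an object is sent to
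$$\operatorname*{colim}_{D\Supset C}\,Y\otimes_\Lambda D\ \in\ \operatorname{Ind}(\operatorname{Cal}(\Lambda_p)^{op}).$$
For $D'\Subset D$, the map $Y\otimes_\Lambda D'\to Y\otimes_\Lambda D$ is a retract of a finite sum of copies of the inclusion $D'\to D$. That inclusion factors through a hyperfinite set, so the map is null in $\operatorname{Cal}(\Lambda_p)$. By Lemma 4.1(1), the colimit is zero. The universal property of the quotient now gives (5.4), together with its naturality.

*Step 4: a class that acts as $\theta$.* Let $\mathcal B\subset\operatorname{Perf}(\mathcal A_{-1})$ be the thick subcategory generated by $P\otimes\mathrm{pt}$. Since $\mathrm{pt}\Subset\mathrm{pt}$, we have $J^{\mathrm{pt}}=h^{\mathrm{pt}}$. Hence $\mathcal B$ maps to zero in $\mathcal R_{-1}$.

The functor $\mathbb Z[\mathbb N]\otimes-$ is an Eilenberg swindle on $\mathcal A_{-1}$, so $K(\mathcal A_{-1})=0$. The category $\mathcal A_{-1}$ is linear over $\mathbb Z[s]/s^m$, so the unit $1-s$ acts on $P\otimes\mathrm{pt}$ and defines a class in $K_1(\mathcal B)$. Let $w$ be the image of this class under
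$$K_1(\mathcal B)\cong K_2(\operatorname{Perf}(\mathcal A_{-1})/\mathcal B)\to K_2(\mathcal R_{-1}).$$

By (5.3), the pairing (5.2) sends $(Y,\nu)\otimes(P\otimes\mathrm{pt})$ to $Y[t]$, with $s$ acting by $\nu t$. In particular, it sends $\mathcal N\otimes\mathcal B$ into $\operatorname{Perf}\mathcal H(\Lambda[t])$, and so it induces a map of localization sequences. It follows that (5.1) sends $y\cdot w$ to the diagonal image of $\pm\theta(y)$.

*Step 5: conclusion.* Multiplication by $y$, followed by (5.1), is a map of augmented simplicial spectra
$$\Sigma^nK(\mathcal R_\bullet)\to\Sigma\,{}^*K(\Lambda_\bullet).$$
By (4.4), $w$ lifts to a finite skeleton $\operatorname{sk}_r|K(\mathcal R_\bullet)|$. The ultrapower functor is exact, so it commutes with finite skeleta. Hence the diagonal image of $\theta(y)$ lies in the image of the ultrapower of the homomorphism
$$\pi_{n+1}\operatorname{sk}_r|K(\Lambda_\bullet)|\to K_{n+1}(\Lambda[t]).$$
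Represent a preimage by a sequence. Almost every term of this sequence is a preimage of $\theta(y)$. ∎

Proposition 5.1 remains true when $A$ only has local units. The rings $(A\otimes TV_p)\rtimes\Gamma$ then have local units, so they satisfy excision. The map for $A$ is thus a direct summand of the map for its unitalization.

## 6. Proof of Theorem A

Fix a $\Gamma$-ring $A$. For a $\Gamma$-ring $R$, put
$$\mathbf F(R)=K((\mathfrak F\otimes A\otimes R)\rtimes\Gamma)\simeq W_\Gamma(A\otimes R),$$
using (K2). This functor preserves filtered colimits and direct sums of rings. For a quiver $Q$, let $\mathbb ZQ$ be its path ring.

**Lemma 6.1.** *If $\Gamma$ acts on a quiver $Q$ with finite vertex stabilizers, then $\mathbf F(\mathbb ZQ)=0$.*

*Proof.* We may assume that $\Gamma\backslash Q$ is finite and connected. Let $\widetilde Q$ be the universal covering tree of one component of $Q$. Let $G$ be the group of pairs $(\gamma,g)$, where $\gamma\in\Gamma$ preserves this component and $g$ is a lift of $\gamma$ to $\widetilde Q$. Let $\phi:G\to\Gamma$ be the projection.

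The group $G$ acts cocompactly on a tree with finite stabilizers. So it is finitely generated and virtually free, and it satisfies FJ by (K1).

For a $\Gamma$-set $S$, the spectrum $H^\Gamma(S;\mathbf K_{A\otimes\mathbb ZQ})$ is the $K$-theory of the following category. Its objects are pairs $(v,x)$, where $v$ is a vertex and $x\in S$. The morphisms $(v,x)\to(v',x')$ are the $A$-linear combinations of pairs
$$(\gamma,\ \text{a path from }\gamma v\text{ to }v')\qquad\text{with }\gamma x=x'.$$
For nonunital $A$, use relative $K$-theory for the unitalization.

There is a corresponding category for $(G,\widetilde Q,\phi^*S)$, and it projects to this one. The projection is essentially surjective because $\Gamma\backslash Q$ is connected. It is fully faithful by unique path lifting. It is also natural in $S$.

So the assembly map for $(\Gamma,A\otimes\mathbb ZQ)$ is the assembly map for $(G,\phi^*A\otimes\mathbb Z\widetilde Q)$ relative to the family $\phi^*\mathcal{VC}yc$. This family contains the virtually cyclic subgroups of $G$, so the map is an equivalence by (K1). ∎

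The next lemma uses the cyclic invariance of Nil-groups; compare [DKR].

**Lemma 6.2.** *For a proper $\Gamma$-set $S$, the augmentation induces an equivalence $\mathbf F(T\mathbb Z[S])\simeq\mathbf F(\mathbb Z)$.*

*Proof.* Let $Q$ be any $\Gamma$-quiver and $X$ an invariant set of vertices. Let $e$ be the corresponding idempotent multiplier of $\mathbb ZQ$. We claim that there is a fibre sequence
$$\mathbf F(e\,\mathbb ZQ\,e)\to\mathbf F(\mathbb ZQ)\to\mathbf F(\mathbb Z(Q\smallsetminus X)).\tag{6.1}$$

Put $B=(\mathfrak F\otimes A\otimes\mathbb ZQ)\rtimes\Gamma$, and cut each path that meets $X$ at its last visit to $X$. This shows that $Be$ is a direct sum of summands of the right module $eBe$, and hence is flat. It also shows that $Be\otimes_{eBe}eB\to BeB$ is bijective. Therefore
$$\operatorname{Perf}(eBe)\to\operatorname{Perf}(B)\to\operatorname{Perf}(B/BeB)$$
is a localization sequence, which proves (6.1).

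Now let $Q$ have vertex set $\{*\}\sqcup S$, with one arrow $*\to x$ and one arrow $x\to *$ for each $x\in S$.

Take $X=\{*\}$. The corner ring is $T\mathbb Z[S]$, and the third term of (6.1) vanishes by Lemma 6.1.

Take $X=S$. The corner ring is the path ring of the quiver with vertex set $S$ and arrow set $S\times S$. So the first term of (6.1) vanishes by Lemma 6.1.

Thus $\mathbf F$ inverts both maps in $T\mathbb Z[S]\to\mathbb ZQ\to\mathbb Z$. Their composite is the augmentation. ∎

*Proof of Theorem A.* By (K1), we may assume that $\Gamma$ is finitely generated, and hence countable and finite-dimensional. Apply Proposition 5.1 to the $\Gamma$-ring $\mathfrak F\otimes A$. It shows that
$$\pi_n|\mathbf F(TV_\bullet)|\to\pi_n\mathbf F(\mathbb Z[t])$$
is onto for $n\ge1$.

For $p\ge0$, the $\Gamma$-set $\Delta^{p+1}$ is proper. By Lemma 6.2, the unit maps give $\mathbf F(\mathbb Z)\simeq|\mathbf F(TV_\bullet)|$. Hence
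$$NK_n((\mathfrak F\otimes A)\rtimes\Gamma)=0$$
for all $n\ge1$ and all $A$.

For any ring $\Omega$ with local units, $NK_{n-1}(\Omega)$ is a direct summand of $NK_n(\Omega[x^{\pm1}])$. Replacing $A$ by Laurent polynomial rings therefore gives the vanishing for all $n\in\mathbb Z$. By (K2), this says that $W_\Gamma(A)\simeq W_\Gamma(A[t])$.

Finally, the cofibre of the $KH$-assembly map is the realization of $[q]\mapsto W_\Gamma(A[t_1,\dots,t_q])$. By what we have proved, this simplicial spectrum is constant. ∎

In terms of the Dirac ring, Theorem A gives, for locally finite-dimensional $\Gamma$,
$$W_\Gamma(A)\simeq KH((\mathfrak F\otimes A)\rtimes\Gamma).\tag{6.2}$$

## 7. Applications

*Proof of Theorem B.* (1) Write $\Gamma$ as the fundamental group of a graph of groups. Consider the finite connected subgraphs containing a base vertex, equipped with compatible finitely generated subgroups of the vertex and edge groups. Their fundamental groups form a filtered system with colimit $\Gamma$.

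By (K1), we may therefore assume that the graph is finite and that its vertex and edge groups are finite-dimensional and satisfy FJ. Then $\Gamma$ is finite-dimensional.

Let $\mathfrak F$ be the Dirac ring of $\Gamma$, let $A$ be a $\Gamma$-ring, and let $H$ be a vertex or edge group. By (K2), $K((\mathfrak F\otimes A)\rtimes-)$ vanishes on the virtually cyclic subgroups of $H$. Since $H$ satisfies FJ, it vanishes on $H$. The same holds for all polynomial rings over $A$, so
$$KH((\mathfrak F\otimes A)\rtimes H)=0.$$
By (K3), $KH((\mathfrak F\otimes A)\rtimes\Gamma)=0$. By (6.2), $W_\Gamma(A)=0$.

(2) Every virtually cyclic subgroup of $Q$ acts on a point or a simplicial line, without inversions and with finite stabilizers. Its preimage in $\Gamma$ thus satisfies FJ by (1). Now apply (K1). ∎

*Proof of Corollary C.* (1) We show that $G=\langle X\mid r\rangle$ is finite-dimensional and satisfies FJ, by induction on the length of the cyclically reduced word $r$.

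If $r$ involves at most one generator, then $G$ is a free product of cyclic groups. It acts on a tree with finite stabilizers, and both assertions follow.

Otherwise, the Magnus–Moldavanskii construction [LySc, IV.5] embeds $G$ in an HNN extension of a one-relator group with a shorter relator. By induction and Theorem B(1), this HNN extension is finite-dimensional and satisfies FJ. Both properties pass to subgroups.

(2) Groups of finite cohomological dimension are torsion-free and are closed under extensions. Apply Theorem B(2) inductively along the series. Free groups have cohomological dimension at most one and satisfy FJ, so poly-free groups are included.

(3) The vertex groups are finite-dimensional, and they satisfy FJ by (K1). Apply Theorem B(1). ∎

*Proof of Corollary D.* Every virtually cyclic subgroup $H\le\Gamma$ is trivial or infinite cyclic. So $RH$ is regular noetherian and $NK_*(RH)=0$. The source of the $NK$-assembly map therefore vanishes, and Theorem A gives $NK_*(R\Gamma)=0$. Applying this to all polynomial rings over $R$ gives $K(R\Gamma)\simeq KH(R\Gamma)$. ∎
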